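# Rationality of the Poincaré series of orbits and cycles of polynomial maps modulo prime powers

Claude

*Autonomous unpublished manuscript*

**Abstract**

The number of orbits of a linear group on $(\mathbb Z/p^n\mathbb Z)^d$ is known to satisfy a linear recurrence in $n$, and the cycles modulo $p^n$ of a polynomial in one variable were described by desJardins–Zieve and Fan–Liao. We remove both the linearity and the restriction to one variable. For an arbitrary group of automorphisms of a scheme of finite type over a ring of $p$-adic integers, we prove that the series counting the orbits is rational, also when the orbits are sorted by size. The same holds for the cycles of an arbitrary endomorphism. The main step is that one finite product of cyclic subgroups sweeps out all orbits at all levels, although the group may be infinite-dimensional.

## 1 Introduction

### 1.1

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$, ramification index $e$ and residue field $k$ of cardinality $q$. Put $\mathcal O_n=\mathcal O/\varpi^n\mathcal O$. Let $X$ be a scheme of finite type over $\mathcal O$ and let $\Gamma$ be a group of $\mathcal O$-automorphisms of $X$. Write $a_n$ for the number of orbits of $\Gamma$ on $X(\mathcal O_n)$, and put

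$$P_\Gamma(T)=\sum_{n\ge1}a_nT^n .$$

Typical examples are groups of polynomial automorphisms of affine space, the Vieta involutions on a Markoff surface, and mapping class groups acting on representation schemes.

We answer the question whether $P_\Gamma(T)$ is always rational, and the same question for the cycles of a map which need not be invertible. We have not seen these questions stated as conjectures. They are the common extension of the results recalled below, and to our knowledge they were open already for nonlinear groups acting on the plane.

### 1.2

For trivial $\Gamma$, rationality is the theorem of Igusa [Igu74] and Meuser [Meu81]. Denef [Den84] proved it for the points which lift to $X(\mathcal O)$. Du Sautoy [dS05] treated the conjugacy classes of the congruence quotients of a compact $p$-adic linear group. For linear actions, Rossmann proved the following.

**Theorem 1.1** ([Ros18, Theorem 8.3])**.** *If $\Gamma$ is a subgroup of $\mathrm{GL}_d(\mathbb Z_p)$ acting on affine $d$-space, then $P_\Gamma(T)$ is rational.*

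The proof uses that the closure of $\Gamma$ is a $p$-adic Lie group. This fails for nonlinear groups: already the shears $(x,y)\mapsto(x,y+h(x))$ form a group of infinite rank.

The known nonlinear results concern one variable, one orbit, or open orbits. The cycles modulo $p^n$ and the minimal decomposition of a polynomial in one variable are described in [DZ94] and [FL11]. In several variables, Mallahi Karai and Weiß [MW26] show that the period of a given point modulo $p^n$ is bounded or of order $p^n$. Cantat and Jang [CJ24] show that a group has finitely many orbit closures if its vector fields span every tangent space, and that infinite orbits have open closure for a large class of groups acting on surfaces. See [GT25] for mapping class groups.

### 1.3

Write $a_n(s)$ for the number of orbits of size $s$ on $X(\mathcal O_n)$. In our main result, $X$ may be singular and $\Gamma$ need not be finitely generated.

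**Theorem 1.2.** *For an integer $m\geq 1$ prime to $p$, the series*

$$P_{\Gamma,m}(T,U)=\sum_{n\ge1,\ j\ge0}a_n(mp^j)\,T^nU^j$$

*is a polynomial over $\mathbb Q$ divided by a finite product of factors $1-p^aT^bU^c$, with integers $a$, $b\ge1$ and $c\ge0$. It vanishes for all but finitely many $m$. In particular $P_\Gamma(T)$ is rational. The same holds for the orbits on the image of $X(\mathcal O)$ in $X(\mathcal O_n)$.*

Thus, for large $n$ in each residue class modulo a suitable integer, $a_n$ is a finite sum of terms $Q(n)p^{\alpha n}$ with $Q$ a polynomial and $\alpha\in\mathbb Q$. Theorem 1.2 rests on a description of all orbits at once.

**Theorem 1.3.** *Let $X$ and $\Gamma$ be as above.*

1. *There exist $\gamma_1,\dots,\gamma_s\in\Gamma$ such that, for all $n$ and all $x\in X(\mathcal O_n)$,*
$$\Gamma x=\{\gamma_1^{t_1}\cdots\gamma_s^{t_s}x\mid t\in\mathbb Z^s\}.$$
2. *The set of $(x,x')\in X(\mathcal O)^2$ with $x'\in\overline{\Gamma x}$ is subanalytic.*
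3. *Each orbit closure in $X(\mathcal O)$ is a compact $\mathbb Q_p$-analytic manifold.*

A set $S$ of endomorphisms of $X$ defines a directed graph on $X(\mathcal O_n)$, with edges $x\to f(x)$ for $f\in S$. Let $c_n$ be the number of connected components of the underlying undirected graph.

**Theorem 1.4.**

1. *The conclusions of Theorem 1.2 hold for the cycles of any endomorphism of $X$ on the sets $X(\mathcal O_n)$.*
2. *Suppose that $X$ is smooth over $\mathcal O$, and that each edge of the graph of $S$ on $X(k)$ lies on a directed cycle. Then $\sum c_nT^n$ is rational.*

The hypothesis on the edges cannot be dropped, and Theorem 1.2 is false in characteristic $p$; see Section 6.2.

### 1.4

The logarithm of an automorphism close to the identity is a vector field. This goes back to Bell [Bel06] and Poonen [Poo14], and it is applied to groups in [CX18] and [CJ24]. We consider the module generated by such logarithms over the ring of all analytic functions, in the spirit of Nagano's theorem on singular foliations [Nag66]. Along the congruence subgroups of $\Gamma$, these modules stabilize after rescaling. This makes them powerful Lie algebras, in general of infinite rank, and the methods of uniform groups [DDMS99] then give an exact formula for the size of each orbit. For linear groups such a formula is used in [Ros18].

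We count the orbits by integrating a function of mass one on each of them. For analytic equivalence relations this technique is developed in [HMR18, Appendix] and [Ngu19].

Section 2 passes from schemes to polydiscs. Section 3 contains the orbit formula. We prove Theorems 1.2 and 1.3 in Section 4 and Theorem 1.4 in Section 5. Section 6 gives applications and counterexamples.

## 2 Subanalytic sets and formal models

### 2.1 Subanalytic sets

Let $\mathbb Z_p\langle y_1,\dots,y_N\rangle$ be the ring of restricted power series, whose coefficients tend to $0$. We call a subset of $\mathbb Z_p^N\times\mathbb Z^r$ *subanalytic* if it is definable in the valued field $\mathbb Q_p$, with its value group, expanded by all restricted power series. Let $\mu$ be the normalized Haar measure on $\mathbb Z_p^N$.

We use the theorem of Denef and van den Dries, in its version with several variables.

**Theorem 2.1** ([DD88], [Clu04]; see also [HMR18, Appendix])**.** *Let $W\subset\mathbb Z_p^N\times\mathbb N^2$ be subanalytic, with fibers $W_{n,j}$. Then $\sum\mu(W_{n,j})T^nU^j$ is a polynomial over $\mathbb Q$ divided by a finite product of factors $1-p^aT^bU^c$, with $a\in\mathbb Z$ and $(b,c)\in\mathbb N^2\setminus\{0\}$.*

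### 2.2 Formal models

A *formal model* is a finite product $R=\prod_{a\in V}R_a$ of complete noetherian local $\mathcal O$-algebras with residue field $k$. The scheme $X$ has the formal model $R=\prod_{a\in X(k)}\widehat{\mathcal O}_{X,a}$, and

$$X(\mathcal O_n)=\operatorname{Hom}_{\mathcal O}(R,\mathcal O_n),\qquad X(\mathcal O)=\operatorname{Hom}_{\mathcal O}(R,\mathcal O).$$

For an arbitrary formal model we take these formulas as definitions. Endomorphisms of $X$ induce endomorphisms of $R$. So, until the end of Section 4, we let $\Gamma$ be any group of $\mathcal O$-automorphisms of any formal model. Ring automorphisms act on points on the right, by $xg=x\circ g$.

Write $R_a=\mathcal O[[x_1,\dots,x_{d_a}]]/I_a$ with $d_a$ minimal, and put

$$B_a=(\varpi\mathcal O)^{d_a},\qquad B=\bigsqcup_{a\in V}B_a .$$

A $\mathbb Z_p$-basis of $\varpi\mathcal O$ identifies $B_a$ with some $\mathbb Z_p^{N_a}$. For $n\geq1$, two points of $B$ are *congruent modulo $\varpi^n$* if they lie in the same $B_a$ and their difference lies in $\Lambda_n=(\varpi^n\mathcal O)^{d_a}$. We have $\Lambda_{n+e}=p\Lambda_n$ and

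$$p^{i+1}\mathbb Z_p^{N_a}\subset\Lambda_n\subset p^i\mathbb Z_p^{N_a}\qquad\text{for } i=\lfloor (n-1)/e\rfloor. \tag{2.1}$$

The ideals $I_a$ cut out $X(\mathcal O)$ in $B$, and $X(\mathcal O_n)$ in the set of classes modulo $\varpi^n$. Subanalytic subsets and submanifolds of $X(\mathcal O)$ are understood through this embedding. Finally put

$$A=\prod_{a\in V}\mathbb Z_p\langle y_1,\dots,y_{N_a}\rangle .$$

This ring is noetherian, $p$-adically complete and torsion free, and $B=\operatorname{Hom}_{\mathbb Z_p}(A,\mathbb Z_p)$. For a group $G$ of automorphisms of $A$, let $G_\ell$ be the kernel of its action on $A/p^\ell A$.

**Lemma 2.2.** *There are a group $G$ of automorphisms of $A$ and a surjection $G\to\Gamma$ with the following properties. The action of $G$ on $B$ respects congruence modulo each $\varpi^n$ and induces the action of $\Gamma$ on $X(\mathcal O_n)$. Each $G_\ell$ has finite index in $G$.*

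*Proof.* Let $G$ be the group of $\mathcal O$-automorphisms of $\prod_a\mathcal O[[x_1,\dots,x_{d_a}]]$ which induce an element of $\Gamma$ on $R$. An isomorphism $R_b\to R_a$ lifts to a local homomorphism of the power series rings. By minimality of $d_a$ and $d_b$, the lift is bijective on cotangent spaces modulo $\varpi$, so it is an isomorphism. Hence $G\to\Gamma$ is onto.

An element of $G$ acts on $B_a$ by power series over $\mathcal O$ with constant terms in $\varpi\mathcal O$. In the coordinates $y$, their terms of degree $j\ge1$ have coefficients in $\varpi^j\mathcal O$. So the action is given by restricted power series over $\mathbb Z_p$, and these have degree at most $e\ell$ modulo $p^\ell$. Therefore $G$ acts on $A$, and its image in $\operatorname{Aut}(A/p^\ell A)$ is finite. □

## 3 The module of logarithms

### 3.1

Let $\mathcal E$ be the ring of $\mathbb Z_p$-linear endomorphisms of $A$, and let $D\subset\mathcal E$ be the finitely generated $A$-module of derivations. Submodules of $D$ are closed and $p$-adically complete, and $D\cap p^j\mathcal E=p^jD$. For $v\in D$ and $x\in B_a$, put $v(x)=((vy_i)(x))_i\in\mathbb Z_p^{N_a}$.

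For $\ell\ge2$, the series $\exp$ and $\log$ are inverse bijections between $p^\ell\mathcal E$ and $1+p^\ell\mathcal E$. If $v\in p^\ell D$, then $\exp v$ is an automorphism, by the Leibniz rule. If $g\in1+p^\ell\mathcal E$ is an automorphism, then $\log g=\lim_j p^{-j}(g^{p^j}-1)$ is a derivation. We put $g^t=\exp(t\log g)$ for $t\in\mathbb Z_p$. Since $(\log g)^i/i!\in p^i\mathcal E$, the map $(x,t)\mapsto xg^t$ is given by restricted power series.

The goal of this section is the following result.

**Theorem 3.1.** *Let $G$ be any group of automorphisms of $A$. There exist $\ell\ge2$ and $g_1,\dots,g_r\in G_\ell$ such that the following holds for every $x\in B$, with $L_x=\sum_i\mathbb Z_p\,(\log g_i)(x)$.*

1. *The closure of $xG_\ell$ is $\{xg_1^{t_1}\cdots g_r^{t_r}\mid t\in\mathbb Z_p^r\}$.*
2. *For every $n\ge1$, the set $xG_\ell$ meets exactly $[L_x+\Lambda_n:\Lambda_n]$ classes modulo $\varpi^n$.*
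3. *The closure of $xG_\ell$ is an analytic submanifold of dimension $\operatorname{rank}L_x$.*

We need three lemmas.

### 3.2

**Lemma 3.2.** *Let $v\in p^2D$. Then $\exp v$ is an isometry of each $B_a$ and respects congruence modulo $\varpi^n$. For $x\in B$ we have $|x\exp(v)-x|=|v(x)|$, and $x\exp(v)\equiv x$ modulo $\varpi^n$ if and only if $v(x)\in\Lambda_n$.*

*Proof.* A matrix $1+pC$, with $C$ integral, is an isometry, and by (2.1) it maps each $\Lambda_n$ onto itself. Since $\exp(v)y_i\equiv y_i$ modulo $p^2A$, for $x,x'\in B_a$ there is such a matrix with

$$x\exp(v)-x'\exp(v)=(1+pC)(x-x').$$

This gives the first statement. For $j\ge2$ we have

$$\frac{v^jy_i}{j!}=\sum_l\frac{\partial}{\partial y_l}\Big(\frac{v^{j-1}y_i}{j!}\Big)\,vy_l,\qquad \frac{v^{j-1}y_i}{j!}\in p^{j-1}A,$$

because $\operatorname{ord}_p(j!)\le j-1$. Summing over $j$ and evaluating at $x$ gives $x\exp(v)-x=(1+pC')\,v(x)$ with $C'$ integral. The other statements follow. □

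For $\ell\ge2$, let $M_\ell\subset p^\ell D$ be the $A$-module generated by the $\log g$ with $g\in G_\ell$.

**Lemma 3.3.** *For all large $\ell$ we have $[M_\ell,M_\ell]\subset p^\ell M_\ell$.*

*Proof.* If $g\in G_\ell$, then $g^p\in G_{\ell+1}$ and $\log g^p=p\log g$. So the submodules $p^{-\ell}M_\ell$ of $D$ increase with $\ell$. Since $A$ is noetherian, for large $\ell$ we have

$$M_{\ell+j}=p^jM_\ell\quad\text{for all }j\ge0. \tag{3.1}$$

Fix such an $\ell$. Let $g,h\in G_\ell$, with logarithms $v,w$. Write $g^{p^j}=1+\alpha$ and $h^{p^j}=1+\beta$, so that $\alpha,\beta\in p^{\ell+j}\mathcal E$. The commutator of these two elements is

$$u_j=1+(\alpha\beta-\beta\alpha)(1+\alpha)^{-1}(1+\beta)^{-1}\in G_{2\ell+2j}.$$

By (3.1), $p^{-2j}\log u_j$ lies in $p^\ell M_\ell$. As $j\to\infty$ we have $p^{-j}\alpha\to v$ and $p^{-j}\beta\to w$, hence $p^{-2j}\log u_j\to[v,w]$. Since $p^\ell M_\ell$ is closed, it contains $[v,w]$.

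For $\varphi,\psi\in A$ we have

$$[\varphi v,\psi w]=\varphi\psi[v,w]+\varphi\,(v\psi)\,w-\psi\,(w\varphi)\,v .$$

Here $v\psi$ and $w\varphi$ lie in $p^\ell A$, so this bracket also lies in $p^\ell M_\ell$. □

Fix such an $\ell\geq 2$ and put $M=M_\ell$. Then $M\subset p^2D$ and $[M,M]\subset p^2M$.

For $v,w\in p^2\mathcal E$, the Campbell–Hausdorff formula gives $\exp(v)\exp(w)=\exp(v*w)$, with

$$v*w=v+w+\sum_{i\ge2}H_i(v,w).$$

Here $p^{i-1}H_i$ is a $\mathbb Z_{(p)}$-linear combination of brackets of length $i$; see [Bou72, Ch. II, §8].

**Lemma 3.4.** *The module $M$ is a group under $*$. If $v,v',w,w'\in M$ satisfy $v-v',\,w-w'\in p^jM$, then*

$$v*w-v'*w'\equiv(v-v')+(w-w')\pmod{p^{j+1}M}. \tag{3.2}$$

*The sets $P_j=\exp(p^jM)$ are normal subgroups of $P=\exp M$, and $\log$ induces isomorphisms $P_j/P_{j+1}\cong p^jM/p^{j+1}M$.*

*Proof.* A bracket of $i$ elements of $M$, one of which is in $p^jM$, lies in $p^{j+2(i-1)}M$. By multilinearity, $H_i(v,w)\in p^{i-1}M$ and $H_i(v,w)-H_i(v',w')\in p^{j+i-1}M$. So the series converges in $M$, and (3.2) holds. The inverse of $v$ is $-v$.

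By (3.2), congruence modulo $p^jM$ is compatible with $*$, so $P_j$ is a normal subgroup. Taking $v'=w'=0$ shows that $\log$ induces a homomorphism $P_j\to p^jM/p^{j+1}M$. It is onto, with kernel $P_{j+1}$. □

The group $P$ contains $G_\ell$, and it may be much larger than the closure of $G_\ell$. We now show that its orbits are nevertheless the orbit closures of $G_\ell$.

### 3.3

*Proof of Theorem 3.1.* Choose $g_1,\dots,g_r\in G_\ell$ whose logarithms generate $M$ over $A$. Fix $x\in B$. Then $L_x=\{v(x)\mid v\in M\}$. Put $N=\{v\in M\mid v(x)=0\}$.

Let $w_1,\dots,w_s\in M$ be any elements whose values at $x$ generate $L_x$. We claim that

$$xP=\{x\exp(t_1w_1)\cdots\exp(t_sw_s)\mid t\in\mathbb Z_p^s\}. \tag{3.3}$$

Consider the map

$$\Theta:N\times\mathbb Z_p^s\to M,\qquad(\nu,t)\mapsto\nu*(t_1w_1)*\cdots*(t_sw_s).$$

Let $v\in M$, and suppose that $\Theta(\nu,t)\equiv v$ modulo $p^jM$. Since $M=N+\sum\mathbb Z_pw_i$, we can write

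$$v-\Theta(\nu,t)=p^j\Big(\nu'+\sum t_i'w_i\Big)\qquad\text{with }\nu'\in N.$$

By (3.2), $\Theta(\nu+p^j\nu',t+p^jt')\equiv v$ modulo $p^{j+1}M$. Starting from $j=0$ and passing to the limit, we find that $\Theta$ is onto. By Lemma 3.2, $\exp\nu$ fixes $x$ for $\nu\in N$. This proves (3.3).

(1) Take $w_i=\log g_i$. The right side of (3.3) is compact, and it lies in the closure of $xG_\ell$ because $\mathbb Z$ is dense in $\mathbb Z_p$. The left side contains $xG_\ell$. So both sides equal this closure.

(2) By (1), we must compute the index in $P$ of the stabilizer $Q$ of the class of $x$ modulo $\varpi^n$. By Lemma 3.2,

$$Q=\exp N_n,\qquad N_n=\{v\in M\mid v(x)\in\Lambda_n\}.$$

For large $j$ we have $p^jM\subset N_n$ and $P_j\subset Q$. Lemma 3.4 gives

$$[P:Q]=\prod_{j\ge0}[P_j:P_{j+1}(Q\cap P_j)]=\prod_{j\ge0}[p^jM:p^{j+1}M+(N_n\cap p^jM)]=[M:N_n].$$

Evaluation at $x$ identifies $M/N_n$ with $(L_x+\Lambda_n)/\Lambda_n$.

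(3) Choose the $w_i$ so that their values at $x$ form a basis of $L_x$. By (3.3), the analytic map $\phi(t)=x\exp\Theta(0,t)$ has image $xP$. Let $|t-t'|=p^{-j}$, and put $v=\Theta(0,t)*(-\Theta(0,t'))$. By (3.2), $v\equiv\sum(t_i-t_i')w_i$ modulo $p^{j+1}M$. So $v(x)$ lies in $L_x$ but not in $p^{j+1}L_x$. Lemma 3.2 now gives

$$|\phi(t)-\phi(t')|=|x\exp(v)-x|=|v(x)|\ge c\,|t-t'|,$$

with $c>0$ depending only on $L_x$. Thus $\phi$ is an injective immersion of a compact manifold, hence an embedding. □

## 4 Rationality of the Poincaré series of orbits

### 4.1

We prove a slightly more general form of Theorem 1.2. Call a family of sets $Y_n\subset X(\mathcal O_n)$ *subanalytic* if the set of $(x,n)\in B\times\mathbb N$ such that the class of $x$ lies in $Y_n$ is subanalytic.

Since $\Lambda_{n+e}=p\Lambda_n$, congruence modulo $\varpi^n$ is a subanalytic condition on $(x,x',n)$. Generators of the ideals $I_a$ become restricted power series in the coordinates $y$. So the sets $X(\mathcal O_n)$ form a subanalytic family, and so do the images of $X(\mathcal O)$.

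**Theorem 4.1.** *Let $\Gamma$ be a group of automorphisms of a formal model, and let $(Y_n)$ be a subanalytic family of $\Gamma$-invariant sets. Then the conclusions of Theorem 1.2 hold for the orbits of $\Gamma$ on the sets $Y_n$.*

Take $G$ as in Lemma 2.2, and $\ell,g_1,\dots,g_r$ as in Theorem 3.1. Let $F$ be a set of representatives of the finite group $G/G_\ell$. Then, for every $x\in B$,

$$\overline{xG}=\{xfg_1^{t_1}\cdots g_r^{t_r}\mid f\in F,\ t\in\mathbb Z_p^r\}. \tag{4.1}$$

*Proof of Theorem 1.3.* Modulo $\varpi^n$, the exponents in (4.1) can be taken in $\mathbb Z$. So the images in $\Gamma$ of the elements of $F$ and of the $g_i$ satisfy (1), listed in reverse order for a left action. Formula (4.1) also gives (2). Each orbit closure of $G$ is a finite disjoint union of translates of one orbit closure of $G_\ell$. So (3) follows from Theorem 3.1(3). □

### 4.2

*Proof of Theorem 4.1.* Let $E(x,x',n)$ be the condition that the classes of $x$ and $x'$ modulo $\varpi^n$ lie in the same $G_\ell$-orbit. It is subanalytic by Theorem 3.1(1).

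Since $G_\ell$ is normal, the $G$-orbit of the class of $x$ is a union of $G_\ell$-orbits of equal size. Their number is

$$\kappa(x,n)=\frac{\#F}{\#\{f\in F\mid E(xf,x,n)\}} .$$

This is a subanalytic function whose values divide $\#F$.

By Theorem 3.1(2), their common size is

$$p^{\lambda(x,n)}=\frac{q^{(n-1)d_a}}{[\mathbb Z_p^{N_a}:L_x+\Lambda_n]}\qquad(x\in B_a).$$

Consider the matrix whose columns are the vectors $(\log g_i)(x)$ and a basis of $\Lambda_n$. The valuation of the index in the denominator is the least valuation of a maximal minor of this matrix. For the basis we can take one of $e$ fixed bases, multiplied by any element of valuation $\lfloor (n-1)/e\rfloor$. Hence $\lambda$ is subanalytic.

The orbit of the class of $x$ has size $\kappa(x,n)p^{\lambda(x,n)}$. In particular, only divisors $m$ of $\#F$ occur. Fix such an $m$, prime to $p$. Let $W^a_{n,j}$ be the set of $x\in B_a$ whose class lies in $Y_n$ and has an orbit of size $mp^j$. These sets are the fibers of a subanalytic set.

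Give each class modulo $\varpi^n$ mass one. The reciprocal of the orbit size then has integral one over each orbit, so

$$a_n(mp^j)=\frac1{mp^j}\sum_{a\in V}q^{(n-1)d_a}\,\mu(W^a_{n,j}).$$

By Theorem 2.1, $P_{\Gamma,m}$ is rational with a denominator $D_0(U)D_1(T,U)$, where $D_1$ collects the factors with $b\ge1$. The series $D_1P_{\Gamma,m}$ lies in $\mathbb Q[U][[T]]$, and its product with the nonzero polynomial $D_0(U)$ has bounded degree in $T$. So $D_1P_{\Gamma,m}$ is itself a polynomial. We may therefore put $U=1$ and sum over $m$. □

## 5 Maps which are not invertible

### 5.1

In a profinite monoid, the sequence $h^{i!}$ converges to an idempotent. We apply this to the monoid of $\mathcal O$-endomorphisms of a formal model. A similar retraction onto an attractor appears in the appendix on affinoid spaces of [Xie25].

*Proof of Theorem 1.4(1).* Let $f$ be an endomorphism of the formal model $R$, and put $\varepsilon=\lim f^{i!}$. The ring $R'=R/\ker\varepsilon$ is a formal model. On it $f$ induces an automorphism, with inverse $\lim f^{i!-1}$.

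A point $x\in X(\mathcal O_n)$ is periodic if and only if $x\varepsilon=x$. Since $\ker\varepsilon=(1-\varepsilon)R$, this means that $x$ factors through $R'$. So the cycles of $f$ are the orbits of a cyclic group of automorphisms of $R'$, and Theorem 4.1 applies. □

This also gives a minimal decomposition in every dimension.

**Corollary 5.1.** *Under an endomorphism of $X$, each point of $X(\mathcal O)$ is attracted to a minimal set. This set is a periodic orbit, or is conjugate to translation by $1$ on $\mathbb Z/m\mathbb Z\times\mathbb Z_p$, with $m$ in a finite set of integers prime to $p$. Being attracted to the same minimal set is a subanalytic relation.*

*Proof.* Modulo each $\varpi^n$, the trajectories of $x$ and $x\varepsilon$ eventually agree. The orbit closure of $x\varepsilon$ is an inverse limit of cycles, and the prime-to-$p$ parts of their lengths are bounded by Theorem 4.1. The map $x\mapsto x\varepsilon$ is given by power series, so the last statement follows from Theorem 1.3(2) for $R'$. □

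### 5.2

A *formal disc* is the formal spectrum of some $\mathcal O[[x_1,\dots,x_d]]$. Morphisms of formal discs are tuples of power series with constant terms in $\varpi\mathcal O$. We now write them on the left.

Let $\tau(h)$ be the Jacobian matrix of $h$ at $0$, modulo $\varpi$. It is multiplicative in $h$. If $\tau(h)$ is invertible, then $h$ is an isomorphism. If $\tau(h)$ is surjective, then $h$ is a projection in suitable coordinates.

*Proof of Theorem 1.4(2).* It suffices to count the components above one connected component $C$ of the graph on $X(k)$. By hypothesis, $C$ is strongly connected. Since $X$ is smooth, its completion $\Delta_a$ at each $a\in C$ is a formal disc.

Let $S(a,b)$ be the closure of the set of morphisms $\Delta_a\to\Delta_b$ induced by compositions of elements of $S$, including the empty composition. These sets are nonempty. On $\Delta_a(\mathcal O_n)$, each $h\in S(a,b)$ agrees with such a composition. Hence $h(x)\sim x$, where $\sim$ means lying in the same connected component.

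Fix $o\in C$. Choose $h\in S(o,o)$ such that the rank $\rho$ of $\tau(h)$ is minimal, and put $\varepsilon=\lim h^{i!}$. Then $\tau(\varepsilon)$ also has rank $\rho$. The image $\Delta$ of $\varepsilon$ is a retract of $\Delta_o$. It is therefore formally smooth over $\mathcal O$, so it is a formal disc, of dimension $\rho$. Write $\varepsilon=\iota\sigma$, where $\iota:\Delta\to\Delta_o$ and $\sigma:\Delta_o\to\Delta$ satisfy $\sigma\iota=1$.

For $h'\in S(o,o)$, the rank of $\tau(\varepsilon h'\varepsilon)$ is at least $\rho$. Therefore

$$\sigma h'\iota\ \text{ is an automorphism of }\Delta. \tag{5.1}$$

For each $a\in C$ choose $\alpha_a\in S(o,a)$ and $\beta_a\in S(a,o)$, with $\beta_o=1$. Put $\sigma_a=\sigma\beta_a$. Every $x\in\Delta_a(\mathcal O_n)$ satisfies

$$x\sim\varepsilon\beta_a(x)=\iota\sigma_a(x). \tag{5.2}$$

By (5.1), the morphism $\sigma_a$ has the section $s_a=\alpha_a\iota(\sigma_a\alpha_a\iota)^{-1}$. So we can write $\Delta_a=\Delta\times\Delta_a'$, with $\sigma_a$ the first projection and $s_a(z)=(z,w_a(z))$. For $u\in\Delta'_a(\mathcal O)$, put $s_{a,u}(z)=(z,w_a(z)+u)$. Then $\tau(s_{a,u})=\tau(s_a)$. By (5.1) again, the morphisms

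$$\gamma_{f,a,u}=\sigma_{f(a)}\,f\,s_{a,u}\qquad(f\in S)$$

have invertible $\tau$, so they are automorphisms of $\Delta$. Let $\Gamma$ be the group that they generate.

Each $x\in\Delta_a(\mathcal O_n)$ equals $s_{a,u}(\sigma_a(x))$ for some $u$, and then $\sigma_{f(a)}(f(x))=\gamma_{f,a,u}(\sigma_a(x))$. So the maps $\sigma_a$ send each connected component into one $\Gamma$-orbit. Conversely, for $z\in\Delta(\mathcal O_n)$, relation (5.2) gives

$$\iota(z)\sim s_{a,u}(z)\sim fs_{a,u}(z)\sim\iota\gamma_{f,a,u}(z).$$

So $\iota$ sends each $\Gamma$-orbit into one component. These two maps are inverse to each other, by (5.2) and $\sigma_o\iota=1$. Thus the components above $C$ correspond to the orbits of $\Gamma$ on $\Delta(\mathcal O_n)$, for all $n$, and Theorem 4.1 applies. □

The generators $\gamma_{f,a,u}$ form an uncountable family in general, even if $S$ is finite. This is why Theorem 4.1 is needed for arbitrary groups.

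## 6 Applications and counterexamples

### 6.1

Theorem 1.2 applies directly to the Vieta involutions on every surface

$$x^2+y^2+z^2+xyz=ax+by+cz+d$$

over $\mathcal O$, including the singular ones and those with finite orbits. We give two further consequences.

**Corollary 6.1.** *Let $\mathbf G$ be a smooth affine group scheme over $\mathbb Z_p$, and let $r\ge1$. The numbers of Nielsen equivalence classes of generating $r$-tuples of $\mathbf G(\mathbb Z/p^n\mathbb Z)$ have a rational generating series.*

*Proof.* The automorphism group of the free group of rank $r$ acts on $\mathbf G^r$. The Frattini subgroup of the compact $p$-adic Lie group $\mathbf G(\mathbb Z_p)$ is open. So there is $n_0$ such that, for $n\ge n_0$, a tuple generates modulo $p^n$ if and only if it generates modulo $p^{n_0}$. The generating tuples thus form a subanalytic family, and Theorem 4.1 applies. □

**Corollary 6.2.** *Let $\varphi$ be a regular function on $X$ and let $x\in X(\mathcal O)$. The proportion of classes modulo $\varpi^n$ which meet $\varphi(\Gamma x)$ tends to a rational number.*

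*Proof.* The limit is the measure of $\varphi(\overline{\Gamma x})$. This set is subanalytic by Theorem 1.3(2), so its measure is rational by Theorem 2.1. □

For the Fibonacci numbers this density was computed by Bragman and Rowland [BR22]. The corollary also covers the Markoff numbers and the coordinates of the orbits of Hénon maps.

### 6.2

**Example 6.3.** The hypothesis on the edges in Theorem 1.4(2) is needed. Let $X$ be the disjoint union over $\mathbb Z_p$ of a plane $X_0$, a second plane with coordinates $(s,u)$, and a line with coordinate $w$. Define $f,g:X\to X_0$ to be the identity on $X_0$, and elsewhere by

$$f(s,u)=(s,s^2u),\quad g(s,u)=(s^2,s^2u),\quad f(w)=(p,w),\quad g(w)=(w,w).$$

Let $S$ consist of $f$, $g$ and all multiplications of one coordinate by a unit.

Taking valuations on $X_0$, we see that $c_n$ is the number of components of a graph on $\{0,\dots,n\}^2$ whose edges preserve the second coordinate $b$. In a row $b<n$, the edges join $i$ to $2i$ for $1\le i\le b/2$, and $1$ to $b$. The edges of the first kind form a forest. The last edge joins two vertices that are already connected exactly when $b$ is a power of $2$. The row $b=n$ has two components. Hence

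$$c_n=2+\sum_{b=0}^{n-1}\big(n-\lfloor b/2\rfloor\big)+\#\{j\ge0\mid 2^j<n\}.$$

The successive differences of the last term have arbitrarily long runs of zeros without being eventually zero. So $\sum c_nT^n$ is not rational.

**Example 6.4.** Theorem 1.2 fails over $\mathbb F_p[[t]]$. Let $\Gamma$ be generated by $x\mapsto(1+t)x$ on the affine line. The order of $1+t$ modulo $t^n$ is $p^{\lceil\log_pn\rceil}$, so

$$a_n-a_{n-1}=(p-1)\,p^{\,n-1-\lceil\log_pn\rceil}\qquad(n\geq2).$$

After division by $p^n$, this sequence is constant on arbitrarily long intervals without being eventually constant. It therefore satisfies no linear recurrence.
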